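\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{quo}[lem]{Question}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Prob}{Prob}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}_3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}


\begin{document}

\title[Finite $p$-groups with almost exponentially small word probabilities]{Finite $p$-groups with almost exponentially small\\ word probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

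\begin{abstract}
By a theorem of Nikolov and Segal, a random tuple of elements of a finite $p$-group $G$ satisfies any given word with probability at least $p^{-|G|}$. We show that this bound is close to the truth: for every prime $p$ there is a uniform pro-$p$ group whose large congruence quotients $G$ admit words that are satisfied with probability at most $\exp\bigl(-|G|^{1/(\log\log|G|)^{1+\epsilon}}\bigr)$.
\end{abstract}

\section{Introduction}

How unlikely can it be that a random tuple of elements of a finite nilpotent group satisfies a given word? For a finite group $G$ and a word $w$ in $k$ letters put
$$P(G,w)=\frac{|\{x\in G^k : w(x)=1\}|}{|G|^k},\qquad \lambda(G)=\inf_w P(G,w),$$
where the infimum runs over the words in any number of letters. N. Nikolov and D. Segal \cite{NS} (see also \cite{Ab}) showed that $\lambda(G)>0$ exactly when $G$ is soluble, and that
\begin{equation}\label{ns}
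\lambda(G)\ge p^{-|G|}\quad\text{for every finite $p$-group $G$.}
\end{equation}
The true order of magnitude has remained unknown, and later work has aimed at replacing (\ref{ns}) by a polynomial bound. A. Amit proposed $1/|G|$ (see \cite{Ab}), and C. Ashurst \cite{As} proposed the same bound for all non-empty fibres of word maps. The inequality $P(G,w)\ge 1/|G|$ is known for groups of class 2 \cite{Le, IS}, for split metacyclic $p$-groups \cite{Le}, for $p$-groups with a cyclic maximal subgroup \cite{CCT}, for words in two letters \cite{So}, for surjective word maps on nilpotent groups \cite{CH} and for certain Engel words in wreath products \cite{HTV}. Other fibres in groups of class 2 are studied in \cite{CIT, KK}. We know of no published upper bound for $\lambda(G)$ on nilpotent groups beyond the trivial $\lambda(G)\le 1/|G|$.

These results concern special groups or special words. For general $p$-groups we prove that it is (\ref{ns}), and not a polynomial bound, that has nearly the right size.

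\begin{teo}\label{main}
Let $p$ be a prime. There is a uniform pro-$p$ group $U$ of dimension $8$ such that, for every $\epsilon>0$ and all sufficiently large $i$, the group $U_i=U/U^{p^i}$ satisfies
$$\lambda(U_i)\le \exp\left(-|U_i|^{1/(\log\log |U_i|)^{1+\epsilon}}\right).$$
Consequently, if $\lambda_p(n)$ is the least value of $\lambda(G)$ on the groups of order $p^n$, then for all sufficiently large $n$
$$\frac{n}{(\log n)^{1+\epsilon}}\le \log\log \frac 1{\lambda_p(n)}\le n\log p+\log\log p .$$
\end{teo}

Thus $\log\log (1/\lambda_p(n))=n^{1+o(1)}$. This excludes, as a general lower bound, not only $|G|^{-C}$ (of which Amit's bound is the case $C=1$), but also $\exp(-(\log|G|)^C)$ and even $\exp(-\exp((\log |G|)^{1-\epsilon}))$.

We follow the strategy by which J. Gonz\'alez-S\'anchez and A. Jaikin-Zapirain \cite{GJ} found $p$-groups with small automorphism group. One first produces the phenomenon in a $p$-adic Lie algebra with few symmetries, and then carries it to the congruence quotients of the associated uniform group.

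\begin{enumerate}
\item We construct a Lie lattice $L\subset\slt(\Q_p)$ and, for each large $J$, a Lie polynomial that vanishes modulo $p^NL$, where $N=J^{1+o(1)}$, with probability at most $(3/4)^{p^J-1}$. A Lie polynomial has no constants and commutes with all automorphisms, so we need $L$ to be rigid. It is chosen so that, with probability at least $1/4$, a random pair in $L$ determines one fixed basis of $\slt(\Q_p)$, up to a scalar and a small error. We then build a polynomial that does not vanish as soon as one out of $p^J-1$ pairs does this.

\item We put $U=\exp(L)$. As in \cite{GJ}, we identify the abelian sections $U^{p^i}/U^{p^{2i}}$ with quotients of the adjoint module. This lets us imitate any Lie polynomial on $L/p^NL$ by a group word on $U_{4N}$.
\end{enumerate}

The difficulty lies in the first part. A sum of fewer than $p^J$ copies of a primitive vector is non-zero modulo $p^J$. But our copies agree only to a bounded precision, and their errors can cancel the sum. Proposition \ref{step} overcomes this: it compresses $p^J-1$ approximate bases into $J^{O(1)}$ new ones and loses only two $p$-adic digits of precision.

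Three ingredients come from other subjects. Lemma \ref{absorb} is Yu. P. Razmyslov's method of absorbing traces into alternating polynomials \cite{Ra}. Lemma \ref{sums}, and the idea of iterating a compression, come from the counterexamples to Artin's conjecture on $p$-adic forms due to G. I. Arkhipov and A. A. Karatsuba \cite{AK}, D. J. Lewis and H. L. Montgomery \cite{LM} and W. D. Brownawell \cite{Br}. Lemma \ref{moments} is an elementary relative of the multiplicativity of norms on $p$-adic distribution algebras \cite{ST}. We prove all three in the form that we need.

Section \ref{prelim} relates words to Lie polynomials and contains these lemmas. Theorem \ref{main} is proved in Section \ref{proof}, and Section \ref{final} discusses what is left open.

\section{Uniform pro-$p$ groups and Lie polynomials}\label{prelim}

The $p$-adic valuation is denoted by $v$. We often use that $v(n!)\le n-1$ for $n\ge1$.

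\subsection{Words in uniform pro-$p$ groups}

Let $L$ be a Lie $\Z_p$-algebra that is free of finite rank as a $\Z_p$-module and satisfies $[L,L]\subseteq p^2L$. The Baker--Campbell--Hausdorff formula turns $L$ into a uniform pro-$p$ group $U=\exp(L)$. We write $\exp X$ for $X\in L$ regarded as an element of $U$, and $U_i=U/U^{p^i}$. The following facts are standard (see \cite[Chapters 4 and 9]{DDMS} and \cite[Lemma 2.1]{GJ}).

\begin{lem}\label{lazard}
\begin{enumerate}
\item $U^{p^i}=\exp(p^iL)$, and the cosets of $U^{p^i}$ correspond to the additive cosets of $p^iL$. In particular, $|U_i|=p^{i\dim U}$.
\item $(\exp X)^n=\exp(nX)$, and conjugation by $x=\exp X$ acts on $L$ as $\Ad x=e^{\ad X}$.
\item If $X,Y\in p^iL$, then $\exp X\exp Y\in\exp(X+Y+p^{2i}L)$.
\end{enumerate}
\end{lem}

We write $\Prob$ for the Haar probability measure on $L^k$. By the first part of the lemma, it induces the uniform distribution on $(U_i)^k$.

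\begin{pro}\label{transfer}
Let $f$ be a Lie polynomial in $k$ variables with coefficients in $\Z_p$, and let $N\ge 1$. There is a word $w$ in $k$ letters such that for all $i\ge 4N$
$$P(U_i,w)\le \Prob\{X\in L^k: f(X)\in p^NL\}.$$
\end{pro}

\begin{proof}
Write $x_j=\exp X_j$. By Lemma \ref{lazard}(1), it suffices to find $w$ such that
\begin{equation}\label{imitate}
w(x_1,\dots,x_k)\in\exp\bigl(p^{3N}f(X)+p^{4N}L\bigr)\quad\text{for all } X\in L^k.
\end{equation}
By Lemma \ref{lazard}(3), the set of $f$ for which this is possible is closed under sums. So we may assume that $f=\beta\,\ad X_{j_1}\cdots\ad X_{j_r}(X_j)$ with $\beta\in\Z_p$ and $r\ge0$.

The operators $T_l=\Ad x_l-1$ lie in $p^2\End(L)$, and $\ad X_l=\log(1+T_l)$. Hence
$$\ad X_{j_1}\cdots\ad X_{j_r}=\sum_{n_1,\dots,n_r\ge1}\pm\frac{T_{j_1}^{n_1}\cdots T_{j_r}^{n_r}}{n_1\cdots n_r}.$$
A term with $n_1+\dots+n_r=n$ has its coefficient in $p^{-n}\Z_p$, so it lies in $p^n\End(L)$. Discard the terms with $n\ge N$, multiply by $p^N\beta$ and approximate the remaining coefficients by integers. This gives an element $\sum_g m_g g$ of the integral group ring of the free group, independent of $X$, such that
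$$p^N\beta\,\ad X_{j_1}\cdots\ad X_{j_r}\equiv\sum_g m_g\Ad g(x_1,\dots,x_k)\pmod{p^{2N}\End(L)}.$$
By parts (2) and (3) of Lemma \ref{lazard}, the word $w=\prod_g g\,x_j^{m_gp^{2N}}g^{-1}$ satisfies (\ref{imitate}).
\end{proof}

\subsection{Lie polynomials on $\slt$}\label{lie}

Let $\g=\slt(\Q_p)$ and $\Lambda=\slt(\Z_p)$, and let $\kappa(x,y)=\tr(\ad x\ad y)=6\tr(xy)$ be the Killing form. Let $\cA_k$ be the set of maps $\g^k\to\g$ given by Lie polynomials with coefficients in $\Z_p$. Let $\cR_k$ be the unital $\Z_p$-algebra of functions $\g^k\to\Q_p$ generated by all $\kappa(f,g)$ with $f,g\in\cA_k$. We put
$$\cM_k=\{f\in\cA_k:\ \cR_kf\subseteq\cA_k\}.$$
This is an $\cR_k$-module and an ideal of the Lie algebra $\cA_k$. A Lie polynomial $f(x_1,\dots,x_n)$ with integer coefficients will be called \emph{absorbing} if $f(f_1,\dots,f_n)\in\cM_k$ for all $k$ and all $f_1,\dots,f_n\in\cA_k$. This property is preserved when we substitute integral Lie polynomials for the variables, and when we take the bracket with an integral Lie polynomial.

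\begin{lem}\label{absorb}
There is a multilinear absorbing Lie polynomial that does not vanish identically on $\slt(\Q)$.
\end{lem}

\begin{proof}
Put $W=\slt(\Q)$. The adjoint module is absolutely irreducible, so by Burnside's theorem $\End(W)$ is spanned by products of operators $\ad y$. Every linear map of $\End(W)$ to itself has the form $T\mapsto\sum_j D_jTD_j'$, and $\ad$ is injective. So for each linear form $\psi$ on $W$ there are $D_j,D_j'\in\End(W)$ with $\psi(x)\cdot 1=\sum_jD_j(\ad x)D_j'$ for all $x\in W$.

Apply this to eight coordinate forms. It follows that $\det(x_1,\dots,x_8)\cdot 1$ is a linear combination of expressions
$$\sum_{\pi\in S_8}\sgn(\pi)\,D_0(\ad x_{\pi(1)})D_1\cdots(\ad x_{\pi(8)})D_8,$$
in which each $D_j$ is a product of operators $\ad y$. One of these expressions is non-zero. Apply it to a new variable, and replace the elements $y$ by distinct new variables. We get a multilinear Lie polynomial $C(x_1,\dots,x_8;\mathbf y)$ that is non-zero on $W$ and alternating in $x_1,\dots,x_8$.

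As $\dim\g=8$, for every $T\in\End(\g)$ we have
$$\sum_{a=1}^8C(x_1,\dots,Tx_a,\dots,x_8;\mathbf y)=\tr(T)\,C(x_1,\dots,x_8;\mathbf y).$$
Take $T=\ad f\ad g$ with $f,g\in\cA_k$. We see that the $\Z_p$-span of the values of $C$ on $\cA_k$ is closed under multiplication by $\kappa(f,g)$. This span is therefore an $\cR_k$-module inside $\cA_k$, and so it lies in $\cM_k$.
\end{proof}

\subsection{Two lemmas on $p$-adic power series}

We work with power series over $\Q_p$, in finitely many variables, whose coefficients tend to $0$. For such a series $H$, or a matrix of such series, $v(H)$ is the least valuation of a coefficient. By Gauss's lemma, $v(HH')=v(H)+v(H')$ for two series $H$ and $H'$. Partial differentiation does not decrease $v$, and an invertible affine change of variables over $\Z_p$ preserves it.

\begin{lem}\label{sums}
Let $J\ge 1$ and $m=4J$. Let $y_1,\dots,y_r\in1+p^2\Z_p$ with $1\le r<p^J$, and put $F(n)=\sum_s y_s^n$. Then there is an integer $\ell$ with $0\le\ell<m$ such that
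$$v\bigl(F(2m+\ell)F(3m-\ell)\bigr)<m.$$
\end{lem}

\begin{proof}
Regard $F(T)=\sum_s\exp(T\log y_s)$ as a power series. Its constant term is $r$, so $v(F)<J$. Hence $H(T)=F(2m+T)F(3m-T)$ has $v(H)<2J$. On the other hand,
$$H(T)=\sum_{n\ge0}h_n\binom Tn,\qquad h_n=\sum_{s,t}y_s^{2m}y_t^{3m}(y_s/y_t-1)^n\in p^{2n}\Z_p,$$
and $h_n$ is an integral combination of $H(0),\dots,H(n)$. Suppose that $p^m$ divides $H(0),\dots,H(m-1)$. Then $v(h_n)\ge\max(m,2n)$ for all $n$. Since the polynomial $\binom Tn$ has valuation at least $-n$, this gives $v(H)\ge m/2=2J$, a contradiction.
\end{proof}

Let $\xi=(\xi_{ab})$ be an $8\times8$ matrix of variables, and put $\langle\xi,\Gamma\rangle=\sum_{a,b}\xi_{ab}\Gamma_{ab}$. For an $8\times 8$ matrix $\alpha$ of non-negative integers we use the multi-index notation $|\alpha|$, $\alpha!$ and $\Gamma^\alpha=\prod_{a,b}\Gamma_{ab}^{\alpha_{ab}}$. If $\Gamma\in M_8(\Z_p)$, then the coefficient of $\xi^\alpha$ in $\exp(p^2\langle\xi,\Gamma\rangle)$ is $p^{2|\alpha|}\Gamma^\alpha/\alpha!$, and its valuation is at least $|\alpha|$.

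\begin{lem}\label{moments}
Let $K\ge4$. For $s$ in a finite set $S$, let $\eta_s,\eta'_s\in\Z_p$ and $\Theta_s,\Xi_s\in M_8(\Z_p)$. For $s,t\in S$ put
$$\Gamma_{ts}=\Xi_t+\Theta_s+p^K\Xi_t\Theta_s,\qquad E_{ts}=\eta_s\eta'_t\exp(p^2\langle\xi,\Gamma_{ts}\rangle),$$
and let
$$H=\sum_{s,t}E_{ts},\qquad H^\Theta=\sum_{s,t}E_{ts}\Theta_s,\qquad H^\Xi=\sum_{s,t}E_{ts}\Xi_t.$$
Then $v(H^\Theta)\ge v(H)-2$ and $v(H^\Xi)\ge v(H)-2$.
\end{lem}

\begin{proof}
Put $\Phi=\sum_s\eta_s\exp(p^2\langle\xi,\Theta_s\rangle)$ and $\Phi'=\sum_t\eta'_t\exp(p^2\langle\xi,\Xi_t\rangle)$. If $\pi$ is a monomial of degree $j$ in the entries of a matrix, then
\begin{equation}\label{derivative}
\sum_s\eta_s\pi(\Theta_s)\exp(p^2\langle\xi,\Theta_s\rangle)=p^{-2j}\pi(\partial/\partial\xi)\Phi
\end{equation}
has valuation at least $v(\Phi)-2j$. The same holds for $\Phi'$. Now let $\pi$ and $\pi'$ be monomials of degrees $j$ and $j'$. In the sum $\sum_{s,t}E_{ts}\pi(\Theta_s)\pi'(\Xi_t)$ substitute
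$$E_{ts}=\eta_s\exp(p^2\langle\xi,\Theta_s\rangle)\cdot\eta_t'\exp(p^2\langle\xi,\Xi_t\rangle)\cdot\sum_{n\ge0}\frac{p^{(K+2)n}}{n!}\langle\xi,\Xi_t\Theta_s\rangle^n .$$
The power $\langle\xi,\Xi_t\Theta_s\rangle^n$ is a $\Z[\xi]$-combination of products of a monomial of degree $n$ in $\Theta_s$ and a monomial of degree $n$ in $\Xi_t$. By (\ref{derivative}), the contribution of the $n$th term has valuation at least
$$v(\Phi\Phi')-2(j+j'+2n)+(K+2)n-v(n!)\ \ge\ v(\Phi\Phi')-2(j+j')+n.$$
For $\pi=\pi'=1$ the contribution of $n=0$ is exactly $\Phi\Phi'$, so $v(H)=v(\Phi\Phi')$. The cases with $j+j'=1$ now give the lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The construction starts from a rigid pair of generators of $\slt$. With $e_{ab}$ the matrix units, let
$$h=\diag(1,2,-3),\qquad e_0=e_{12}+e_{23}+e_{31}+e_{21},$$
$$e=[h,e_0]=-e_{12}+5e_{23}-4e_{31}+e_{21}.$$
The four summands of $e$ are eigenvectors of $\ad h$ with distinct eigenvalues. Hence the subalgebra generated by $h$ and $e$ contains $e_{12}$, $e_{23}$ and $e_{31}$, and so it is all of $\slt(\Q)$.

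For $x,y\in\g$ write $y_n=(\ad x)^ny$, and define
$$I_1=\kappa(x,x),\quad I_2=\kappa(y,y),\quad I_3=\kappa(y_2,[y_1,y]),\quad I_4=\kappa(y_4,[y_2,y]).$$
These functions are bihomogeneous in $(x,y)$, of bidegrees $(2,0)$, $(0,2)$, $(3,3)$ and $(6,3)$. None of them vanishes at $(h,e)$. Indeed, $I_1(h,e)=84$ and $I_2(h,e)=-12$. In the traces that give $I_3(h,e)$ and $I_4(h,e)$ only the positions $12$, $23$ and $31$ contribute. These two values are $\pm120$ times the Vandermonde determinants of $(-1,5,-4)$ and of $(1,25,16)$, respectively.

Fix a $\Z$-basis $z^1,\dots,z^8$ of $\slt(\Z)$, and let $\bar z^1,\dots,\bar z^8\in\slt(\Q)$ be the dual basis with respect to $\kappa$.

\begin{pro}\label{pair}
There are $d\ge1$ and maps $c:\g^2\to\Q_p$ and $u^a,\bar u^a:\g^2\to\g$ $(1\le a\le8)$, all bihomogeneous of bidegree $(d,d)$, with the following properties.
\begin{enumerate}
\item $c$ is a rational multiple of a monomial in $I_1,\dots,I_4$. Each $u^a$ and each $\bar u^a$ is a $\Q$-linear combination of maps $If$, where $I$ is such a monomial and $f$ is an absorbing Lie polynomial in two variables.
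\item $c(h,e)=1$, $u^a(h,e)=z^a$ and $\bar u^a(h,e)=\bar z^a$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $V$ be the $\Q$-span of the values at $(h,e)$ of the bihomogeneous absorbing polynomials in two variables. The Lie monomials in $h$ and $e$ span $\slt(\Q)$, so $V\ne0$ by Lemma \ref{absorb}. As $V$ is invariant under $\ad h$ and $\ad e$, it is an ideal. Thus $V=\slt(\Q)$. Choose bihomogeneous absorbing polynomials $f_1,\dots,f_8$ whose values at $(h,e)$ form a basis.

The bidegrees of $1$, $I_3$, $I_4$ and $I_3I_4$ represent all four classes modulo $2$. So every pair $(d_1,d_2)$ with $d_1\ge9$ and $d_2\ge6$ is the bidegree of a monomial in $I_1,\dots,I_4$. For $d$ large we can therefore multiply each $f_j$ by such a monomial so that its bidegree becomes $(d,d)$. The values at $(h,e)$ still form a basis, and suitable rational combinations give the maps $u^a$ and $\bar u^a$. For $c$ take a monomial of bidegree $(d,d)$ divided by its value at $(h,e)$.
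\end{proof}

We can now define the group. The functions $c$, $\kappa(\bar z^a,u^b)$ and $\kappa(\bar u^a,z^b)$ are polynomials with rational coefficients in the coordinates of $x$ and $y$ with respect to $z^1,\dots,z^8$. Choose $\gamma\ge0$ such that multiplication by $p^\gamma$ brings into $\Z_p$ all these coefficients, and also the rational numbers that occur in Proposition \ref{pair}(1). Put $Q=\gamma+8$ and
$$L=p^{3Q}\left(\Z_ph+p^Q\Z_pe_0+p^{2Q}\Lambda\right),\qquad U=\exp(L).$$
Since $[L,L]\subseteq p^{6Q}\Lambda\subseteq p^QL$, the group $U$ is uniform of dimension $8$.

A \emph{frame} in $k$ variables is a tuple $\varphi=(c;u^1,\dots,u^8;\bar u^1,\dots,\bar u^8)$ with $c\in\cR_k$ and $u^a,\bar u^a\in\cM_k$. To it we attach the matrix-valued functions
$$A=\bigl(\kappa(\bar z^a,u^b)\bigr)_{a,b},\qquad B=\bigl(\kappa(\bar u^a,z^b)\bigr)_{a,b}.$$
Given frames $\varphi_1,\dots,\varphi_r$, we write $c_s,u_s^a,\bar u_s^a,A_s,B_s$ for the data of $\varphi_s$. The entries of $A_s$ and $B_s$ need not belong to $\cR_k$. However, the two bases are dual, so
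\begin{equation}\label{relative}
(B_tA_s)_{ab}=\kappa(\bar u_t^a,u_s^b)\in\cR_k.
\end{equation}
We say that the family $\varphi_1,\dots,\varphi_r$ is \emph{$(\nu,K)$-aligned} at a point $X\in L^k$ if, at that point,
$$\min_s v(c_s)=\nu<\infty\qquad\text{and}\qquad A_s\equiv B_s\equiv c_s\cdot 1\pmod{p^{\nu+K}}\ \text{ for all } s.$$

\begin{lem}\label{start}
There is a constant $\nu_0$ with the following property. For each $r\ge 1$ there is a family of $r$ frames in $2r$ variables that is $(\nu_0,8)$-aligned at all points of $L^{2r}$ outside a set of measure at most $(3/4)^r$.
\end{lem}

\begin{proof}
Let $\varphi_s$ be obtained from the maps of Proposition \ref{pair} by multiplying them by $p^\gamma$ and substituting $x=X_{2s-1}$ and $y=[X_{2s-1},X_{2s}]$. It is a frame by Proposition \ref{pair}(1). Independent random elements of $L$ can be written as
$$X_{2s-1}=p^{3Q}(\tau h+p^Q\sigma e_0+p^{2Q}Z),\qquad X_{2s}=p^{3Q}(\tau' h+p^Q\sigma' e_0+p^{2Q}Z'),$$
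where $\tau,\sigma,\tau',\sigma'\in\Z_p$ and $Z,Z'\in\Lambda$ are independent and Haar distributed. With $\delta=\tau\sigma'-\tau'\sigma$ we have
$$p^{-3Q}x\equiv\tau h,\qquad p^{-7Q}y\equiv\delta e\pmod{p^Q\Lambda}.$$
Put $\nu_0=\gamma+10Qd$. By bihomogeneity, Proposition \ref{pair}(2) and the choice of $\gamma$,
$$p^{-\nu_0}c_s\equiv(\tau\delta)^d,\qquad p^{-\nu_0}A_s\equiv p^{-\nu_0}B_s\equiv(\tau\delta)^d\cdot1\pmod{p^8}.$$
So the family is $(\nu_0,8)$-aligned as soon as $\tau\delta$ is a unit for at least one $s$. For each $s$ this happens with probability $(1-1/p)^2\ge1/4$, and these events are independent.
\end{proof}

The following compression is the heart of the proof. Put $q=p(p-1)$, so that the $q$th power of any unit of $\Z_p$ lies in $1+p^2\Z_p$.

\begin{pro}\label{step}
Let $4\le K\le8$, and let $\varphi_1,\dots,\varphi_r$ be frames with $1\le r<p^J$. There is a family of at most $(4J)^{65}$ frames, in the same variables, with the following property. At every point where the given family is $(\nu,K)$-aligned, the new family is $(\nu',K-2)$-aligned for some $\nu'$ with
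$$\nu'+1\le 20qJ(\nu+1).$$
\end{pro}

\begin{proof}
Put $m=4J$. The new frames are indexed by the pairs $(\ell,\alpha)$, where $0\le\ell<m$ and $\alpha$ is an $8\times8$ multi-index with $|\alpha|<m$. There are at most $m^{65}$ such pairs. Given one of them, define for $1\le s,t\le r$
$$\rho_{ts}=p^{K(m-|\alpha|)}\,\frac{p^{2|\alpha|}}{\alpha!}\;c_s^{\,q(2m+\ell)-|\alpha|-1}\;c_t^{\,q(3m-\ell)-|\alpha|-1}\;(B_tA_s-c_tc_s\cdot1)^\alpha .$$
The exponents of $c_s$ and $c_t$ are at least $2qm-m\ge3m$. By (\ref{relative}), $\rho_{ts}\in\cR_k$. Hence the formulas
$$c'=\sum_{s,t}\rho_{ts}c_tc_s,\qquad u'^{\,a}=\sum_{s,t}\rho_{ts}c_tu_s^a,\qquad \bar u'^{\,a}=\sum_{s,t}\rho_{ts}c_s\bar u_t^a$$
define a frame. Its matrices are $A'=\sum\rho_{ts}c_tA_s$ and $B'=\sum\rho_{ts}c_sB_t$.

Fix a point at which the given family is $(\nu,K)$-aligned, and evaluate everything there. Each of $c'$, $A'$ and $B'$ is a homogeneous polynomial of degree $5qm$ in the $c_s$ and the entries of the $A_s$ and $B_s$. Let us divide all the latter quantities by $p^\nu$, which divides $c'$, $A'$ and $B'$ by $p^{5qm\nu}$. Now $c_s\in\Z_p$ and $A_s\equiv B_s\equiv c_s\cdot 1\pmod{p^K}$, and the set $S$ of those $s$ for which $c_s$ is a unit is not empty.

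For all $s$ and $t$, the matrix $B_tA_s-c_tc_s\cdot 1$ is divisible by $p^K$. Therefore
\begin{equation}\label{negligible}
v(\rho_{ts})\ge Km+3m\qquad\text{if } s\notin S\text{ or }t\notin S.
\end{equation}
For $s\in S$ write
$$A_s=c_s(1+p^K\Theta_s),\qquad B_s=c_s(1+p^K\Xi_s),\qquad y_s=c_s^q\in1+p^2\Z_p,$$
with $\Theta_s,\Xi_s\in M_8(\Z_p)$. For $s,t\in S$ we then have $B_tA_s-c_tc_s\cdot 1=p^Kc_tc_s\Gamma_{ts}$, with $\Gamma_{ts}$ as in Lemma \ref{moments}. Thus
\begin{equation}\label{mainterm}
\rho_{ts}c_tc_s=p^{Km}\,y_s^{2m+\ell}\,y_t^{3m-\ell}\,\frac{p^{2|\alpha|}}{\alpha!}\,\Gamma_{ts}^\alpha .
\end{equation}

Let $H_\ell$, $H_\ell^\Theta$ and $H_\ell^\Xi$ be the series of Lemma \ref{moments} for the weights $\eta_s=y_s^{2m+\ell}$ and $\eta'_t=y_t^{3m-\ell}$. Write $[\xi^\alpha]$ for the coefficient of $\xi^\alpha$. By (\ref{negligible}) and (\ref{mainterm}), the frame with index $(\ell,\alpha)$ satisfies, modulo $p^{Km+3m}$,
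\begin{equation}\label{three}
\begin{aligned}
c'&\equiv p^{Km}[\xi^\alpha]H_\ell,\\
A'-c'\cdot1&\equiv p^{Km+K}[\xi^\alpha]H_\ell^\Theta,\\
B'-c'\cdot1&\equiv p^{Km+K}[\xi^\alpha]H_\ell^\Xi .
\end{aligned}
\end{equation}

Let $\mu=\min_{0\le \ell<m} v(H_\ell)$. The constant term of $H_\ell$ is
$$\Bigl(\sum_{s\in S}y_s^{2m+\ell}\Bigr)\Bigl(\sum_{t\in S}y_t^{3m-\ell}\Bigr),$$
so $\mu<m$ by Lemma \ref{sums}. The coefficient of $\xi^\alpha$ in $H_\ell$ has valuation at least $|\alpha|$. Hence the value $\mu$ is attained by a coefficient with $|\alpha|<m$. By (\ref{three}), the least valuation of $c'$ over the new family is exactly $Km+\mu$.

By Lemma \ref{moments}, all $H^\Theta_\ell$ and $H^\Xi_\ell$ have valuation at least $\mu-2$. Also $3m\ge\mu+K-2$, because $m\ge 4$. So (\ref{three}) gives, for every new frame,
$$A'\equiv B'\equiv c'\cdot1\pmod{p^{Km+\mu+K-2}}.$$
Undoing the division, we find that the new family is $(\nu',K-2)$-aligned with $\nu'=5qm\nu+Km+\mu$. Finally, $\nu'+1\le5qm\nu+9m\le5qm(\nu+1)$.
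\end{proof}

\begin{cor}\label{rare}
There is a constant $D$ such that for every large $J$ there are a Lie polynomial $f$ over $\Z_p$ and a positive integer $N\le DJ\log J\,(\log\log J)^{66}$ with
$$\Prob\{X: f(X)\in p^NL\}\le(3/4)^{p^J-1}.$$
\end{cor}

\begin{proof}
Put $J_0=J$, and for $j=0,1$ let $J_{j+1}$ be the least integer with $p^{J_{j+1}}>(4J_j)^{65}$. Then $J_1=O(\log J)$ and $J_2=O(\log\log J)$. Take the family of $p^J-1$ frames given by Lemma \ref{start}. Apply Proposition \ref{step} three times, with $(J,K)$ replaced by $(J_0,8)$, $(J_1,6)$ and $(J_2,4)$ in turn. We obtain frames $\varphi_1,\dots,\varphi_r$ with $r\le(4J_2)^{65}$. At every point $X$ outside a set of measure at most $(3/4)^{p^J-1}$, they are $(\nu,2)$-aligned for some $\nu$ with
$$\nu+1\le\nu_1:=(20q)^3J_0J_1J_2(\nu_0+1).$$
Put $N=(r+1)\nu_1$, which has the required size, and
$$f=\sum_{s=1}^rp^{s-1}c_s^{\,r}\,u_s^1 .$$
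Since $\cM_k$ is an $\cR_k$-module contained in $\cA_k$, the map $f$ is given by a Lie polynomial over $\Z_p$.

At a point $X$ as above, the coefficient of $z^1$ in $f(X)$ is $\sum_sp^{s-1}c_s^r(A_s)_{11}$. If $v(c_s)=\nu$, then the $s$th term has valuation exactly $(r+1)\nu+s-1$. If $v(c_s)>\nu$, then it has valuation at least $(r+1)\nu+r$. The first case occurs, so there is a unique term of least valuation, and this valuation is less than $(r+1)\nu+r<N$. Hence $f(X)\notin p^N\Lambda$. As $L\subseteq\Lambda$, we get $f(X)\notin p^NL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $\epsilon>0$ and a large $i$, put $J=\lfloor i/(\log i)^{1+\epsilon/2}\rfloor$. The integer $N$ of Corollary \ref{rare} then satisfies $4N\le i$. By Proposition \ref{transfer},
$$\lambda(U_i)\le(3/4)^{p^J-1}.$$
Since $|U_i|=p^{8i}$, we have $\log\log|U_i|=\log i+O(1)$. Therefore
$$J-\frac{8i}{(\log\log|U_i|)^{1+\epsilon}}\longrightarrow\infty\quad\text{as } i\to\infty,$$
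and the first assertion follows.

For the second one, let $i=\lfloor n/8\rfloor$, and let $G$ be the direct product of $U_i$ and a group of order $p^{n-8i}$. Then $\lambda(G)\le\lambda(U_i)$. The first assertion, with $\epsilon/2$ in place of $\epsilon$, gives the lower bound for $\log\log(1/\lambda_p(n))$. The upper bound is (\ref{ns}).
\end{proof}

\section{Final remarks}\label{final}

The groups $U_i$ are powerful and have rank $8$. So the estimate (\ref{ns}) remains almost sharp for powerful $p$-groups and for $p$-groups of bounded rank. Theorem \ref{main} also limits in the same way any general lower bound for $\lambda(G)$ on finite soluble groups.

The nilpotency class of $U_i$ is at most $i$. Hence, if $\lambda(G)\ge|G|^{-C(c)}$ holds for all finite $p$-groups of class at most $c$, then $C(c)\ge\exp\bigl(c/(\log c)^{1+\epsilon}\bigr)$ for all large $c$. By \cite{Le, IS} one can take $C(2)=1$.

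Theorem \ref{main} determines $\log\log(1/\lambda_p(n))$ only up to a factor $(\log n)^{1+\epsilon}$. The loss arises when Proposition \ref{step} is applied for the second time, since this multiplies a valuation of order $J$ by a degree of order $\log J$. A loss of the same kind occurs in the anisotropic $p$-adic forms of \cite{AK, LM, Br}. We have not been able to decide whether it is necessary.

\begin{quo}
Let $p$ be a prime. Is there $\delta>0$ such that $\lambda(G)\le\exp(-|G|^\delta)$ for infinitely many finite $p$-groups $G$?
\end{quo}

\end{document}
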